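\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{maintheorem}{Theorem}
\newtheorem{maincorollary}{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Pf}[1]{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\divi}{div}

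\title{Stably irrational cubic hypersurfaces over real closed fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the stable rationality of smooth cubic hypersurfaces whose real locus is semi-algebraically connected. Over every non-Archimedean real closed field, and in every dimension at least three that is not a power of two, we construct an open set of such cubics that are not stably rational.

In even dimensions some of these cubics become rational over the algebraic closure. The obstruction is an invariant of zero-cycles, carried by points over valued fields in which $-1$ is a sum of squares, but not of few squares.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\part*{Introduction}

Let $X$ be a smooth projective variety over a real closed field $R$. If $X$ is stably rational, then its real locus $X(R)$ is non-empty and semi-algebraically connected. How far this condition is from being sufficient is one of the basic questions of real birational geometry. By a theorem of Comessatti \cite{Com}, it implies rationality for geometrically rational real surfaces, and in particular for cubic surfaces. The same holds for smooth four-dimensional intersections of two real quadrics \cite{HKT}, but not for all geometrically rational threefolds \cite{BW}. We refer the reader to \cite{CTP-real} and \cite{BP} for recent work on threefolds, both over $\RR$ and over other real closed fields.

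Among hypersurfaces, the question is most pressing for cubics. In degree at least four, a very general hypersurface of any positive dimension is stably irrational already over $\CC$, by the work of Hotchkiss \cite{Hot} and of B\"ohning, von Bothmer, Pirutka, and Zhang \cite{BBPZ}. Engel, de Gaay Fortman, and Schreieder \cite{EGFS} proved the same for cubic threefolds. For complex cubics of dimension at least four the problem is open, while special cubics are known to be stably rational \cite{TZ}. Stably irrational cubics of large dimension exist over fields with a rich arithmetic, such as the function field of the parameter space or fields of iterated Laurent series (see \cite{CL} and \cite{CT-cubic}). A real closed field, however, has only one non-trivial algebraic extension. Over such a field, the only examples of dimension at least four that we know of are the cubics whose real locus has two components.

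\subsection*{Connected cubics}
Colliot-Th\'el\`ene, Pirutka, and Scavia \cite{CTPS} constructed smooth cubic threefolds, and smooth intersections of two quadrics, over the field of real Puiseux series that are not stably rational although their real locus is semi-algebraically connected. This is the closest predecessor of the present article. We show that such cubics exist in arbitrarily large dimension, and in fact in almost every dimension. Recall that a real closed field is \emph{non-Archimedean} if it contains a positive element smaller than every positive rational number.

\begin{maintheorem}\label{thm_main}
Let $R$ be a non-Archimedean real closed field, and let $n\geq 3$ be an integer that is not a power of $2$. There is a non-empty set of cubic forms in $n+2$ variables over $R$, open in the order topology, each of which defines a smooth hypersurface $X\subset\PP^{n+1}_R$ such that
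\begin{enumerate}[(i)]
\item the real locus $X(R)$ is non-empty and semi-algebraically connected, and
\item $X$ is not universally $\CH_0$-trivial.
\end{enumerate}
In particular, $X$ is neither stably rational nor retract rational over $R$.
\end{maintheorem}

The examples are explicit. Write $n=a+b$, where $a$ is a power of $2$ and $1\leq b\leq a-1$, and let $\eps>0$ be infinitesimal. In Section \ref{section_main} we prove that every sufficiently small smooth perturbation of
\begin{equation}\label{eqn_F}
F_\eps=s\,(x_1^2+\cdots+x_a^2+t^2)-t\,(y_1^2+\cdots+y_b^2+\eps s^2+\eps t^2)
\end{equation}
has the stated properties.

\subsection*{Geometrically rational cubics}
The failure of stable rationality in Theorem \ref{thm_main} need not be visible over the algebraic closure. The next theorem is proved in Section \ref{section_rational}.

\begin{maintheorem}\label{thm_rational}
If, in addition, $n$ is even, then there is a smooth cubic $X\subset\PP^{n+1}_R$ that satisfies \textup{(i)} and \textup{(ii)} and is rational over $R(\sqrt{-1})$.
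\end{maintheorem}

Thus, over these fields, Comessatti's criterion does not extend from cubic surfaces to geometrically rational cubic sixfolds. In certain odd dimensions one can instead make the real locus as simple as possible (see Section \ref{section_oval}).

\begin{maintheorem}\label{thm_oval}
If $n=2^j-1$ with $j\geq2$, then there is a smooth cubic $X\subset\PP^{n+1}_R$ that is not universally $\CH_0$-trivial and whose real locus is semi-algebraically homeomorphic to $\PP^n(R)$.
\end{maintheorem}

\subsection*{Components without real points}
A component of $X(R)$ defines an invariant of zero-cycles, namely the parity of the number of points that lie on it. To show that a component stays inside a bounded region, one typically uses that a sum of squares is at least as large as each of its terms. A given argument uses this only for a bounded number of squares. It therefore remains valid over henselian valued fields in which $-1$ is a sum of squares, provided that enough squares are needed. The points of $X$ over such fields can form an isolated piece containing no real point at all. We are guided by the following dictionary:

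\vspace{1em}
\begin{center}
\begin{tabular}{c|c}
real points & valued points \\ \hline
ordered field & henselian field with an anisotropic Pfister form\\
a sum of squares bounds its terms & Lemma \ref{lemma_cancellation}\\
bounded component & isolated domain (Definition \ref{def_domain})\\
parity of a zero-cycle on a component & norm of a symbol (Proposition \ref{prop_reciprocity})\\
\end{tabular}
\end{center}
\vspace{1em}

The resulting criterion, Theorem \ref{thm_criterion}, is a form of the specialization method of Voisin \cite{Voi} and Colliot-Th\'el\`ene--Pirutka \cite{CTP}, which is also the method of \cite{CTPS}. The use of quadrics that locally become subforms of a Pfister form goes back to Colliot-Th\'el\`ene and Ojanguren \cite{CTO}. The idea that the vanishing of a class along a boundary can replace a resolution of singularities is due to Schreieder \cite{Sch}. Our version works directly on $X$, without a model, and reduces the proof to an estimate of valuations.

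\subsection*{The field of real numbers}
Stable rationality is an infinite disjunction of first-order conditions, one for each bound on the size of a parametrization. Our theorems therefore do not transfer to $\RR$, but their bounded versions do. We say that a smooth cubic $X\subset\PP^{n+1}$ has a \emph{stable parametrization of size at most $D$} if, for some $r\leq D$, there is a birational map $X\times\Aff^r\dashrightarrow\Aff^{n+r}$ such that the map and its inverse are given, in the first standard affine chart of $\PP^{n+1}$, by quotients of polynomials of degree at most $D$.

\begin{maincorollary}\label{cor_real}
Let $n\geq3$ not be a power of $2$. For every $D$ there is a non-empty Euclidean open set of smooth real cubic $n$-folds with connected real locus that have no stable parametrization over $\RR$ of size at most $D$. If $n$ is even, this set may be chosen to contain cubics that are rational over $\CC$.
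\end{maincorollary}

\subsection*{What remains open}
We do not decide whether Theorem \ref{thm_main} holds for $R=\RR$. We also prove nothing in dimensions $4,8,16,\ldots$, where our construction produces a disconnected real locus (see Remark \ref{remark_power}).

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\bigskip
\part{An obstruction from valued points}
\bigskip

\section{Symbols and quadratic forms}\label{section_symbols}

This section collects the results on quadratic forms and Milnor $K$-theory that we use. All fields in this article, including residue fields of valuations, have characteristic zero.

\subsection{Symbols}
For a field $E$, write $k_m(E)=K_m^M(E)/2$. The symbol $\{u_1,\ldots,u_m\}\in k_m(E)$ depends only on the classes of the $u_i\in E^\ast$ modulo squares. The associated \emph{Pfister form} is
\begin{equation*}
\Pf{u_1,\ldots,u_m}=\langle1,-u_1\rangle\otimes\cdots\otimes\langle1,-u_m\rangle .
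\end{equation*}
We write $a\langle u\rangle$ for the diagonal form with $a$ entries equal to $u$. If $a=2^j$ and $-1$ is repeated $j$ times, then
\begin{equation}\label{eqn_pfister}
\Pf{-1,\ldots,-1}=a\langle1\rangle \qquad\text{and}\qquad \Pf{-1,\ldots,-1,u}=a\langle1\rangle\perp a\langle-u\rangle .
\end{equation}

\begin{theorem}[Elman--Lam {\cite[Section 3]{EL}}]\label{thm_EL}
The symbol $\{u_1,\ldots,u_m\}$ is non-zero in $k_m(E)$ if and only if $\Pf{u_1,\ldots,u_m}$ is anisotropic over $E$.
\end{theorem}

For a finite extension $E/L$ there is a norm $N_{E/L}\colon k_m(E)\to k_m(L)$. Norms are transitive, and the composite $k_m(L)\to k_m(E)\to k_m(L)$ is multiplication by $[E:L]$.

Let $C$ be an integral smooth projective curve over $L$, and let $c\in C$ be a closed point. The completion of $L(C)$ at $c$ is a field of Laurent series $\kappa(c)(\!(\pi)\!)$. The residue map $\partial_c\colon k_{m+1}(L(C))\to k_m(\kappa(c))$ factors through this completion, where it satisfies
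\begin{equation}\label{eqn_residue}
\partial_c(\{f\}\cdot\theta)=\ord_c(f)\,\theta \qquad\text{for } \theta\in k_m(\kappa(c)).
\end{equation}
The \emph{reciprocity law} states that
\begin{equation}\label{eqn_reciprocity}
\sum_{c\in C}N_{\kappa(c)/L}\big(\partial_c\beta\big)=0\qquad\text{for every }\beta\in k_{m+1}(L(C)).
\end{equation}
For these facts see \cite[Chapter 7]{GS} or \cite[Sections 1 and 2]{Rost}.

\subsection{Henselian fields}
Valuations are written additively and may have any rank. If $(E,v)$ is henselian, then $v$ extends uniquely to every finite extension, and the extension is again henselian. Moreover, $1+z$ is a square in $E$ whenever $v(z)>0$.

\begin{lemma}\label{lemma_cancellation}
Let $\langle c_1,\ldots,c_r\rangle$ be anisotropic over a henselian field $(E,v)$. Then
\begin{equation*}
v(c_1z_1^2+\cdots+c_rz_r^2)=\min_i v(c_iz_i^2)
\end{equation*}
for all $z_1,\ldots,z_r\in E$.
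\end{lemma}

\begin{proof}
Let $S$ be the sum. We may assume that the minimum is finite and is attained at $i=1$. If $v(S)>v(c_1z_1^2)$, then $1-S/(c_1z_1^2)=w^2$ for a unit $w$. The vector $(wz_1,z_2,\ldots,z_r)$ is then non-zero and isotropic, a contradiction.
\end{proof}

We also use two elementary ways of recognizing anisotropic forms.
\begin{enumerate}[(A)]
\item A diagonal form over a valued field is anisotropic if its entries are units and its reduction is anisotropic. Indeed, an isotropic vector can be scaled to have non-zero reduction.
\item If $\psi$ is anisotropic over $E$ and $\tau$ is an indeterminate, then $\psi\otimes\langle1,-\tau\rangle$ is anisotropic over $E(\tau)$. Indeed, the value of $\psi$ on a non-zero polynomial vector is a non-zero polynomial of even degree.
\end{enumerate}

\begin{theorem}[Pfister \cite{Pfi}; see also {\cite[Chapter XI, Section 2]{Lam}}]\label{thm_level}
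Let $k$ be a formally real field, let $a\geq2$ be a power of $2$, and let $\xi_1,\ldots,\xi_{a-1}$ be indeterminates. Then $a\langle1\rangle$ is anisotropic over
\begin{equation*}
k_0=k(\xi_1,\ldots,\xi_{a-1})\Big(\sqrt{-1-\xi_1^2-\cdots-\xi_{a-1}^2}\Big).
\end{equation*}
\end{theorem}

The following lemma provides the field over which we will find a non-trivial point.

\begin{lemma}\label{lemma_testfield}
Let $(R,v)$ be a valued field with formally real residue field $k$, and let $a\geq 2$ be a power of $2$. There is a henselian valued extension $L_0$ of $R$ containing units $\xi_1,\ldots,\xi_a,\mu$ such that $\xi_1^2+\cdots+\xi_a^2=-1$ and the reduction of $a\langle1\rangle\perp a\langle-\mu\rangle$ is anisotropic.
\end{lemma}

\begin{proof}
Give the rational function field $R(\xi_1,\ldots,\xi_{a-1},\mu)$ the Gauss valuation. Its residue field $k(\xi_1,\ldots,\xi_{a-1},\mu)$ is formally real, so the reduction of $-1-\xi_1^2-\cdots-\xi_{a-1}^2$ is not a square. Adjoin a square root $\xi_a$ of this element, extend the valuation, and let $L_0$ be the henselization. The residue field of $L_0$ is $k_0(\mu)$, and we conclude by Theorem \ref{thm_level} and (B).
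\end{proof}

\section{Isolated domains}\label{section_domains}

In this section we fix a valued field $(R,v)$ and a projective variety $X$ over $R$, and we construct invariants of zero-cycles on $X$. Recall that $X$ is \emph{universally $\CH_0$-trivial} if the degree map $\CH_0(X_L)\to\ZZ$ is an isomorphism for every field extension $L/R$. A smooth projective variety that is retract rational, and in particular one that is stably rational, is universally $\CH_0$-trivial \cite[Lemme 1.5]{CTP}.

\begin{definition}\label{def_domain}
A \emph{domain} in $X$ consists of
\begin{itemize}
\item an affine open subset $X^\circ\subset X$,
\item generators $g_1,\ldots,g_r$ of the $R$-algebra $\calO(X^\circ)$, and
\item units $u_1,\ldots,u_m\in\calO(X^\circ)^\ast$.
\end{itemize}
Let $E$ be a henselian valued extension of $R$. A point $P\in X(E)$ is \emph{bounded} if it lies in $X^\circ$ and $v(g_i(P))\geq0$ for all $i$. It is \emph{interior} if all of these inequalities are strict. The \emph{symbol} of a point $P\in X^\circ(E)$ is
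\begin{equation*}
\alpha(P)=\{u_1(P),\ldots,u_m(P)\}\in k_m(E).
\end{equation*}
We say that the domain is
\begin{enumerate}[(i)]
\item \emph{isolated} if, for every $E$, every bounded $E$-point with non-zero symbol is interior;
\item \emph{inhabited} if, for some $E$, there is a bounded $E$-point $P$ such that the $u_i(P)$ have valuation zero and the reduction of $\Pf{u_1(P),\ldots,u_m(P)}$ is anisotropic.
\end{enumerate}
\end{definition}

Fix an isolated domain, a henselian valued extension $L$ of $R$, and elements $\tau_1,\ldots,\tau_r\in L$ of valuation zero. For a finite extension $E/L$ and a point $P\in X(E)$, put
\begin{equation*}
\theta(P)=\begin{cases}\alpha(P)\cdot\{\tau_1,\ldots,\tau_r\}&\text{if $P$ is bounded,}\\ 0&\text{otherwise.}\end{cases}
\end{equation*}
This is an element of $k_{m+r}(E)$, and its formation commutes with finite extensions of $E$. Regarding a closed point $P$ of $X_L$ as a $\kappa(P)$-point, we obtain a homomorphism on the group of zero-cycles:
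\begin{equation*}
\iota\colon Z_0(X_L)\longrightarrow k_{m+r}(L),\qquad [P]\longmapsto N_{\kappa(P)/L}\big(\theta(P)\big).
\end{equation*}

\begin{proposition}\label{prop_reciprocity}
The homomorphism $\iota$ factors through $\CH_0(X_L)$.
\end{proposition}

\begin{proof}
Let $\nu\colon C\to X_L$ be the normalization of an integral closed curve in $X_L$, and let $f\in L(C)^\ast$. We regard each closed point $c\in C$ as a $\kappa(c)$-point of $X$. By the properties of the norm,
\begin{equation}\label{eqn_goal}
\iota(\nu_\ast\divi f)=\sum_{c\in C}\ord_c(f)\,N_{\kappa(c)/L}\big(\theta(c)\big),
\end{equation}
and we must show that this sum vanishes.

If $\nu(C)$ does not meet $X^\circ$, every term is zero. We may therefore view the $u_i$ and $g_i$ as elements of $L(C)$. Put
\begin{equation*}
h_i=\tau_i+g_i^2\in L(C).
\end{equation*}
If some $h_i$ is zero, then $v(g_i(c))=0$ at every point $c$ above $X^\circ$. No point of $C$ is then interior, and since the domain is isolated, all $\theta(c)$ vanish. So we may assume that the $h_i$ are non-zero, and we define
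\begin{equation*}
\gamma=\{u_1,\ldots,u_m,h_1,\ldots,h_r\}\in k_{m+r}(L(C)).
\end{equation*}

We claim that, for every closed point $c$, the classes $\gamma$ and $\theta(c)$ have the same image in $k_{m+r}\big(\kappa(c)(\!(\pi)\!)\big)$. Note that in $\kappa(c)(\!(\pi)\!)$ a function that is regular and non-zero at $c$ is equal to its value at $c$ times a square. There are four cases.
\begin{enumerate}[(a)]
\item \emph{The point $c$ does not lie above $X^\circ$.} Then some $g_i$ has a pole at $c$. Otherwise the map $\Spec L(C)\to X^\circ$ would extend to $\Spec\calO_{C,c}$, because the $g_i$ generate $\calO(X^\circ)$, and the extension would agree with $\nu$ because $X$ is separated. For this index $i$, the element $h_i=g_i^2(1+\tau_ig_i^{-2})$ is a square in the completion. Both classes vanish.
\item \emph{The point $c$ lies above $X^\circ$ but is not bounded.} Then $v(g_i(c))<0$ for some $i$. As $\kappa(c)$ is henselian, $h_i(c)=g_i(c)^2\big(1+\tau_ig_i(c)^{-2}\big)$ is a non-zero square. Hence $h_i$ is a square in the completion, and both classes vanish.
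\item \emph{The point $c$ is bounded and $\alpha(c)=0$.} In the completion we have $\{u_1,\ldots,u_m\}=\alpha(c)=0$, so both classes vanish.
\item \emph{The point $c$ is bounded and $\alpha(c)\neq0$.} Then $c$ is interior, so each $h_i(c)=\tau_i\big(1+\tau_i^{-1}g_i(c)^2\big)$ is $\tau_i$ times a non-zero square. In the completion, $\gamma=\alpha(c)\cdot\{\tau_1,\ldots,\tau_r\}=\theta(c)$.
\end{enumerate}
This proves the claim. By \eqref{eqn_residue} we have $\partial_c(\{f\}\cdot\gamma)=\ord_c(f)\,\theta(c)$ for all $c$. The reciprocity law \eqref{eqn_reciprocity} for $\{f\}\cdot\gamma$ now shows that \eqref{eqn_goal} is zero.
\end{proof}

\begin{theorem}\label{thm_criterion}
Suppose that $X$ has a domain that is isolated and inhabited, and that $X\smallsetminus X^\circ$ has an $R$-point. Then $X$ is not universally $\CH_0$-trivial.
\end{theorem}

\begin{proof}
Let $P_0$ be an $R$-point of $X\smallsetminus X^\circ$, and let $P_1\in X(E)$ be a point as in Definition \ref{def_domain}~(ii). Give $E(\tau_1,\ldots,\tau_r)$ the Gauss valuation, and let $L$ be its henselization. By (B), the reduction of
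\begin{equation*}
\Pf{u_1(P_1),\ldots,u_m(P_1),\tau_1,\ldots,\tau_r}
\end{equation*}
is anisotropic over the residue field of $L$. By (A), the form itself is anisotropic over $L$. Viewing $P_0$ and $P_1$ as $L$-points, we get $\iota([P_1])\neq0$ from Theorem \ref{thm_EL}, while $\iota([P_0])=0$. By Proposition \ref{prop_reciprocity}, the cycle $[P_1]-[P_0]$, which has degree zero, is non-zero in $\CH_0(X_L)$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\bigskip
\part{Cubic hypersurfaces over real closed fields}
\bigskip

\section{An oval without real points}\label{section_oval}

In this section we prove Theorem \ref{thm_oval}, which is the simplest application of Theorem \ref{thm_criterion}. The conventions introduced here remain in force for the rest of the article.

Let $R$ be a non-Archimedean real closed field. The convex hull of $\ZZ$ in $R$ is a valuation ring with formally real residue field, and we denote its valuation by $v$. Fix an element $\eps>0$ of the maximal ideal and put $e=v(\eps)>0$. Note that $\eps$ is a square in $R$.

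For a form $G$ over $R$, let $\Vert G\Vert\in R$ be the largest absolute value of a coefficient. If $\Vert G\Vert<\eps^N$, then every coefficient of $G$ has valuation at least $Ne$. For a tuple $x=(x_i)$ we abbreviate $\sum x_i^2$ to $x\cdot x$.

Two observations will be used without further comment. Since non-empty open subsets of $R^N$ are Zariski dense, every non-empty open set of cubic forms has a non-empty open subset of smooth members. Since a binary cubic over $R$ has a zero, a cubic hypersurface of positive dimension has an $R$-point on every hyperplane.

\begin{proof}[Proof of Theorem \ref{thm_oval}]
Let $a=2^j=n+1$, and let $X\subset\PP^a_R$ be a smooth cubic with equation
\begin{equation*}
s\,(x\cdot x+\eps s^2)+G(s,x)=0,\qquad x=(x_1,\ldots,x_a),\qquad\Vert G\Vert<\eps^2.
\end{equation*}

\textsc{The real locus.} The point $p=(1:0:\cdots:0)$ does not lie on $X$. There is an integer $M$ such that $|\partial_sG(s,x)|\leq M\eps^2(1+s^2)$ for all $s\in R$ and all $x\in R^a$ with $x\cdot x=1$. For such $x$, the cubic polynomial $\eps s^3+s+G(s,x)$ has positive derivative everywhere, and hence exactly one root in $R$. Projection from $p$ is therefore a continuous semi-algebraic bijection $X(R)\to\PP^n(R)$. As $X(R)$ is closed and bounded, it is a homeomorphism \cite[Theorem 2.5.8]{BCR}.

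\textsc{The domain.} Let $X^\circ=X\cap\{s\neq0\}$ and set $s=1$. Take $g_i=x_i$ and $u_1=\cdots=u_j=-1$. At a bounded point we have $v(G)\geq2e$, so
\begin{equation*}
v(x\cdot x)=v(\eps+G)=e.
\end{equation*}
If the symbol of the point is non-zero, then $a\langle1\rangle$ is anisotropic by Theorem \ref{thm_EL} and \eqref{eqn_pfister}. Lemma \ref{lemma_cancellation} gives $2v(x_i)\geq e$ for all $i$. The domain is thus isolated.

Let $L_0$ be as in Lemma \ref{lemma_testfield}. Substitute $x_i=\sqrt\eps\,\xi_i$ for $i<a$ and $x_a=\sqrt\eps\,T$ in the equation, and divide by $\eps$. The result is a polynomial in $T$ with integral coefficients whose reduction is $T^2-\bar\xi_a^{\,2}$. Hensel's lemma provides a root of valuation zero, and so a bounded $L_0$-point. Since the reduction of $a\langle1\rangle$ is anisotropic, the domain is inhabited. Theorem \ref{thm_criterion} now applies.
\end{proof}

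\begin{remark}
With $-\eps$ in place of $\eps$, the real locus would acquire a second component, a small oval around $p$. The proof shows that zero-cycles still detect this oval after its real points have disappeared. The argument needs $a\langle1\rangle$ to be anisotropic over a field in which $(a+1)\langle1\rangle$ is isotropic, and this is why $n+1$ has to be a power of $2$. In the next section we add one more entry to the symbol, which makes room for up to $a-1$ further variables.
\end{remark}

\section{Connected cubics}\label{section_main}

The goal of this section is to prove Theorem \ref{thm_main}. Since $n\geq3$ is not a power of $2$, we can write
\begin{equation*}
n=a+b,\qquad a=2^j\geq2,\qquad 1\leq b\leq a-1.
\end{equation*}
We use coordinates $s$, $t$, $x=(x_1,\ldots,x_a)$, and $y=(y_1,\ldots,y_b)$ on $\PP^{n+1}$. The form \eqref{eqn_F} is
\begin{equation*}
F_\eps=s\,(x\cdot x)-t\,(y\cdot y)+c_\eps(s,t),\qquad\text{where}\quad c_\eps(s,t)=-t\,(\eps s^2-st+\eps t^2).
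\end{equation*}
We define $F_\eta$ and $c_\eta$ by the same formulas for an element $\eta$ of any real closed field. If $0<\eta<1/2$, then $c_\eta$ has three distinct linear factors. The inequality $b\leq a-1$ is used in Section \ref{section_obstruction}, and the inequality $b\geq1$ in Section \ref{section_connected}.

\subsection{The obstruction}\label{section_obstruction}
Let $G$ be a cubic form with $\Vert G\Vert<\eps^{10}$ such that $X=\{F_\eps+G=0\}$ is smooth. Let $X^\circ=X\cap\{st\neq0\}$, and set $s=1$. The equation of $X^\circ$ is then
\begin{equation}\label{eqn_affine}
x\cdot x+t^2=t\,(y\cdot y+\eps+\eps t^2)-G(1,t,x,y).
\end{equation}
We make $X^\circ$ into a domain by taking
\begin{equation*}
\eps^2t,\qquad\eps^2t^{-1},\qquad\eps^2x_1,\ldots,\eps^2x_a,\qquad\eps^2y_1,\ldots,\eps^2y_b
\end{equation*}
as generators, and $u_1=\cdots=u_j=-1$ and $u_{j+1}=t$ as units.

\begin{lemma}\label{lemma_isolated}
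This domain is isolated.
\end{lemma}

\begin{proof}
Let $(t,x,y)$ be a bounded point with non-zero symbol over a henselian field $E$. By Theorem \ref{thm_EL} and \eqref{eqn_pfister}, the form $a\langle1\rangle\perp a\langle-t\rangle$ is anisotropic over $E$. Since $b+1\leq a$, so is its subform
\begin{equation*}
\psi=a\langle1\rangle\perp(b+1)\langle-t\rangle .
\end{equation*}

We first remove the perturbation. All coordinates of the point have valuation at least $-2e$, and $v(t)\leq2e$. Therefore
\begin{equation*}
v(G)\geq10e-6e>3e\geq v(\eps t).
\end{equation*}
It follows that $\eps-G/t=\eps\big(1-G/(\eps t)\big)=w^2$ for some $w\in E$ with $2v(w)=e$. Equation \eqref{eqn_affine} becomes
\begin{equation*}
x\cdot x+t^2=t\,\big(y\cdot y+w^2+(\sqrt\eps\,t)^2\big).
\end{equation*}

Label the two elements $w$ and $\sqrt\eps\,t$ as $z$ and $z'$ in such a way that $v(z)\leq v(z')$. Then
\begin{equation*}
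2v(z)=e+2\min\{0,v(t)\}\qquad\text{and}\qquad 2v(z')=e+2\max\{0,v(t)\},
\end{equation*}
and the equation reads
\begin{equation}\label{eqn_key}
x\cdot x-t\,(y\cdot y+z^2)=t\,z'^2-t^2.
\end{equation}
We have $v(tz'^2)\geq e+2v(t)$, whatever the sign of $v(t)$. So the right-hand side of \eqref{eqn_key} has valuation exactly $2v(t)$. The left-hand side is $\psi(x,y,z)$. By Lemma \ref{lemma_cancellation}, each of its terms has valuation at least $2v(t)$, that is,
\begin{equation*}
v(x_i)\geq v(t),\qquad 2v(y_i)\geq v(t),\qquad e+2\min\{0,v(t)\}\geq v(t).
\end{equation*}
The last inequality says that $-e\leq v(t)\leq e$. The first two then give $v(x_i)\geq-e$ and $v(y_i)\geq-e$. Hence every generator has valuation at least $e$, and the point is interior.
\end{proof}

\begin{lemma}\label{lemma_inhabited}
This domain is inhabited.
\end{lemma}

\begin{proof}
Let $L_0$, $\xi_i$, and $\mu$ be as in Lemma \ref{lemma_testfield}. Substitute
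\begin{equation*}
s=1,\qquad t=\mu,\qquad y=0,\qquad x_i=\mu\xi_i\ \ (i<a),\qquad x_a=\mu T
\end{equation*}
in $F_\eps+G$. We obtain a polynomial in $T$ with integral coefficients whose reduction is $\bar\mu^2(T^2-\bar\xi_a^{\,2})$. By Hensel's lemma it has a root of valuation zero. The corresponding $L_0$-point is bounded. Its Pfister form is $a\langle1\rangle\perp a\langle-\mu\rangle$, which has unit entries and anisotropic reduction.
\end{proof}

Since $X$ has an $R$-point with $s=0$, Theorem \ref{thm_criterion} gives the following.

\begin{proposition}\label{prop_obstruction}
If $\Vert G\Vert<\eps^{10}$ and $X=\{F_\eps+G=0\}$ is smooth, then $X$ is not universally $\CH_0$-trivial. \qed
\end{proposition}

\subsection{The real locus}\label{section_connected}
We begin over the real numbers and then pass to $R$.

\begin{lemma}\label{lemma_connected}
Let $\eta\in\RR$ with $0<\eta<1/2$, and let $Y=\{F_\eta=0\}\subset\PP^{n+1}_\RR$. Then $Y$ has no real singular point, and $Y(\RR)$ is connected.
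\end{lemma}

\begin{proof}
At a singular point we have $sx=0$, $ty=0$, and
\begin{equation*}
\partial_sF_\eta=x\cdot x+t^2-2\eta st=0,\qquad \partial_tF_\eta=2st-y\cdot y-\eta s^2-3\eta t^2=0.
\end{equation*}
Suppose that the point is real. If $st=0$, then the two displayed equations force all coordinates to vanish. If $st\neq0$, then $x=0$ and $y=0$, and $(s:t)$ is a multiple zero of $c_\eta$. Both cases are impossible.

Thus $Y(\RR)$ is a compact manifold of dimension $n$. Its intersection with $\{s=0\}$ is given by $t\,(y\cdot y+\eta t^2)=0$. This is the real projective space $\{s=t=0\}$, which has dimension $n-1$ and is therefore nowhere dense in $Y(\RR)$. So it suffices to show that the affine part
\begin{equation*}
Z=\big\{(t,x,y)\ \big\vert\ x\cdot x=t\,\big(y\cdot y+d(t)\big)\big\},\qquad d(t)=\eta-t+\eta t^2,
\end{equation*}
is connected.

The projection $(t,x,y)\mapsto(t,y)$ is proper on $Z$. Its non-empty fibers are points or spheres of dimension $a-1\geq1$, and so are connected. It is therefore enough to show that its image $S$ is connected. Since $d(t)>0$ for $t\leq0$, we have
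\begin{equation*}
S=\big\{(t,y)\in\RR\times\RR^b\ \big\vert\ t\geq0\ \text{ and }\ y\cdot y+d(t)\geq0\big\}.
\end{equation*}
Note that $d(t)>-1/(4\eta)$ for all $t$. Starting from any point of $S$, move $y$ away from the origin along a ray until $y\cdot y\geq1/(4\eta)$, which is possible because $b\geq1$. Then decrease $t$ to $0$. This path stays in $S$ and ends in the connected subset $\{0\}\times\RR^b$ of $S$.
\end{proof}

Semi-algebraic connectedness of the real locus of a cubic is a first-order condition on its coefficients, expressed by the same formula over all real closed fields. To see this, apply Hardt's triviality theorem \cite[Theorem 9.3.2]{BCR} to the universal family of real loci over the field of real algebraic numbers. It partitions the space of forms into finitely many semi-algebraic sets over which the family is trivial. Both the trivializations and the number of semi-algebraically connected components of a fiber are preserved by extension to a larger real closed field \cite[Section 5.3]{BCR}.

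\begin{proposition}\label{prop_connected}
There is an element $\delta_0>0$ of $R$ such that the real locus of $\{F_\eps+G=0\}$ is semi-algebraically connected whenever $\Vert G\Vert<\delta_0$.
\end{proposition}

\begin{proof}
Consider the following statement: for every $\eta$ with $0<\eta<1/2$ there is $\delta_0>0$ such that the real locus of $\{F_\eta+G=0\}$ is semi-algebraically connected whenever $\Vert G\Vert<\delta_0$.

Over $\RR$, the absence of real singular points is an open condition, by compactness. By Lemma \ref{lemma_connected} and Ehresmann's theorem, the real locus of a small perturbation of $F_\eta$ is diffeomorphic to that of $F_\eta$, and hence connected. So the statement holds over $\RR$. It is a first-order sentence, so it holds over $R$ by the Tarski--Seidenberg principle \cite[Chapter 5]{BCR}. Take $\eta=\eps$.
\end{proof}

\subsection{Proof of Theorem \ref{thm_main}}
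The smooth forms $F_\eps+G$ with $\Vert G\Vert<\min\{\eps^{10},\delta_0\}$ make up a non-empty open set. Each of them satisfies (i) by Proposition \ref{prop_connected} and (ii) by Proposition \ref{prop_obstruction}. \qed

\begin{remark}\label{remark_power}
If $n$ is a power of $2$, one may take $a=n$ and $b=0$, and Proposition \ref{prop_obstruction} remains true. However, the set $S$ in the proof of Lemma \ref{lemma_connected} is then a union of two disjoint intervals, so these cubics are stably irrational for the classical reason. The variables $y_i$ join the two real components. As long as there are fewer than $a$ of them, the domain stays isolated.
\end{remark}

\section{Geometric rationality and the real numbers}\label{section_rational}

In this section we choose a perturbation that contains two disjoint linear spaces over the algebraic closure. We then deduce Theorem \ref{thm_rational} and Corollary \ref{cor_real}.

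\subsection{Disjoint linear spaces}
Suppose that $n$ is even, so that both $a$ and $b$ are even. Put
\begin{equation*}
H=\sum_{i=1}^{a/2}x_{2i-1}\,(x_{2i-1}^2+x_{2i}^2)+\sum_{i=1}^{b/2}y_{2i-1}\,(y_{2i-1}^2+y_{2i}^2).
\end{equation*}

\begin{lemma}\label{lemma_rational}
Let $R'$ be any real closed field, and let $\eta\in R'$ with $0<\eta<1/2$. The cubic $X_\delta=\{F_\eta+\delta H=0\}$ is smooth for all but finitely many $\delta\in R'$. Whenever it is smooth, it is rational over $R'(\sqrt{-1})$.
\end{lemma}

\begin{proof}
We work over $R'(\sqrt{-1})$. The form $F_\eta+\delta H$ is the sum of $c_\eta(s,t)$ and of the terms
\begin{equation*}
(\sigma+\delta z)(z^2+w^2),
\end{equation*}
where $(\sigma,z,w)$ runs through the triples $(s,x_{2i-1},x_{2i})$ and $(-t,y_{2i-1},y_{2i})$.

\textsc{Smoothness.} Let $\delta\neq0$. At a singular point, each triple satisfies
\begin{equation*}
w\,(\sigma+\delta z)=0\qquad\text{and}\qquad\delta\,(z^2+w^2)+2z\,(\sigma+\delta z)=0.
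\end{equation*}
So either $\sigma+\delta z=0$ and $z^2+w^2=0$, or else $w=0$ and $z\,(3\delta z+2\sigma)=0$. In both cases $\sigma=0$ implies $z=w=0$, so that $(s,t)\neq(0,0)$. In both cases, moreover, $z^2+w^2$ equals $0$ or $4\sigma^2/(9\delta^2)$. The vanishing of the derivatives with respect to $s$ and $t$ therefore says that $(s:t)$ is a multiple zero of
\begin{equation*}
c_\eta(s,t)+\lambda\,(p\,s^3-q\,t^3),\qquad\lambda=\frac{4}{27\delta^2},
\end{equation*}
for some integers $0\leq p\leq a/2$ and $0\leq q\leq b/2$. For each pair $(p,q)$, the discriminant of this binary cubic is a polynomial in $\lambda$ that does not vanish at $\lambda=0$. Hence only finitely many $\delta$ give a singular cubic.

\textsc{Rationality.} Let $\ell_+$ and $\ell_-$ be two non-proportional linear factors of $c_\eta$. Let $\Lambda_\pm$ be the linear space defined by $\ell_\pm(s,t)=0$ and by $w=\pm\sqrt{-1}\,z$ for each of the triples above. These two spaces lie in $X_\delta$, have dimension $n/2$, and are disjoint.

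In coordinates $(\mathbf p,\mathbf q)$ adapted to $\Lambda_+$ and $\Lambda_-$, the equation of $X_\delta$ is $A+B=0$, where $A$ and $B$ have bidegrees $(2,1)$ and $(1,2)$. If $X_\delta$ is smooth, then $A$ and $B$ are both non-zero, since otherwise $X_\delta$ would be singular along $\Lambda_+$ or $\Lambda_-$. The line joining general points $\mathbf p\in\Lambda_+$ and $\mathbf q\in\Lambda_-$ then meets $X_\delta$ in exactly one further point, namely $B(\mathbf p,\mathbf q)\,\mathbf p-A(\mathbf p,\mathbf q)\,\mathbf q$. As $X_\delta$ is irreducible of dimension $n$, this defines a birational inverse to the projection $X_\delta\dashrightarrow\Lambda_+\times\Lambda_-$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_rational}]
By Lemma \ref{lemma_rational} we can choose $\delta\in R$ with $0<\delta<\min\{\eps^{10},\delta_0\}$ such that $X=\{F_\eps+\delta H=0\}$ is smooth, and $X$ is then rational over $R(\sqrt{-1})$. Since $\Vert\delta H\Vert=\delta$, Propositions \ref{prop_obstruction} and \ref{prop_connected} apply.
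\end{proof}

\subsection{Transfer to the real numbers}
We conclude with the consequence for cubics over $\RR$ stated in the introduction.

\begin{proof}[Proof of Corollary \ref{cor_real}]
Fix $D$. For a smooth cubic form $F$, having a stable parametrization of size at most $D$ is a first-order condition on the coefficients of $F$. Indeed, it asserts the existence of finitely many coefficients for which certain polynomials of bounded degree are zero or non-zero, and certain others are or are not divisible by the dehomogenization of $F$.

Consider the sentence asserting that there are a cubic form $F$ and an element $\rho>0$ with the following property: every form $F'$ with $\Vert F'-F\Vert<\rho$ is smooth, has semi-algebraically connected real locus, and has no stable parametrization of size at most $D$. If $n$ is even, require in addition that $F=F_\eta+\delta H$ for some $\delta$ and some $\eta$ with $0<\eta<1/2$.

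By the proofs of Theorems \ref{thm_main} and \ref{thm_rational}, this sentence holds over the field of real Puiseux series. By the Tarski--Seidenberg principle it holds over $\RR$. When $n$ is even, the cubic $\{F=0\}$ is rational over $\CC$ by Lemma \ref{lemma_rational}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
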